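\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{{\bar{\QQ}}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Pcal}{{\mathcal P}}
\newcommand{\Tcal}{{\mathcal T}}
\newcommand{\gh}{{\mathfrak h}}
\newcommand{\Ht}{{\tilde H}}
\newcommand{\e}{\epsilon}
\newcommand{\GL}{\operatorname{GL}}
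\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Heights of special subvarieties]{Heights and degrees of\\
special subvarieties of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S\subset\PP^N$ be a Shimura variety, let $Z$ be a special
subvariety of $S$, and let $\Delta(Z)$ be the sum of the degrees of the
Galois conjugates of $Z$. We prove that the height of the Chow form of
$Z$ satisfies
\[
  h(Z)\ll_\e \deg(Z)\,\Delta(Z)^\e .
\]
When $S$ is of abelian type, the recently proven absence of
Landau--Siegel zeros allows us to replace the last factor by
$\log 2\Delta(Z)$, which is best possible. This answers a question of
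Baldi, Binyamini, Daw and Urbanik, and it extends the known upper bounds
for Hecke correspondences to all special subvarieties.
\end{abstract}

\maketitle

\section*{Prelude}

The modular polynomials $\Phi_n(X,Y)$, which relate the $j$-invariants
of cyclically $n$-isogenous elliptic curves, are notorious for the size
of their coefficients. The constant term of $\Phi_2$ already has fifteen
digits. In 1974 Mahler~\cite{Mahler} showed that the logarithm of the
largest coefficient of $\Phi_n$ is $O(n^{3/2})$, and ten years later
Cohen~\cite{Cohen} found that it is asymptotic to $6\psi(n)\log n$,
where $\psi(n)$ is the degree of $\Phi_n$ in either variable.
Autissier~\cite{Autissier} subsequently explained Cohen's estimate by an
exact formula in Arakelov theory.

The curves $\Phi_n=0$ are the first examples of special subvarieties of
positive dimension, and the subject has since developed in two
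directions. One is the exact calculation of arithmetic volumes of
particular families, such as Hilbert modular surfaces~\cite{BBK} and
orthogonal Shimura varieties~\cite{Hormann}. The other is the search for
general upper bounds, which are needed both for computing with modular
equations and for applying the arithmetic B\'ezout theorem to problems
of unlikely intersections. This paper belongs to the second direction.

\section*{Introduction}

Let $S$ be a Shimura variety, by which we mean a connected component of
the variety attached to a Shimura datum and a level, with its canonical
model over $\Qbar$. Fix a locally closed embedding
\[
  S\subset\PP^N
\]
defined over $\Qbar$. An irreducible subvariety $Z\subset S$ has a
degree $\deg(Z)$, a field of definition $\QQ(Z)$, and a height $h(Z)$,
namely those of its closure in $\PP^N$. The height is the absolute
logarithmic height of the Chow form. (See
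Section~\ref{section:heights} for the normalization.) We set
\[
  \Delta(Z)=[\QQ(Z):\QQ]\deg(Z).
\]

Kieffer~\cite{Kieffer} bounded the heights of the modular equations of
Hecke correspondences on Shimura varieties of PEL type. Recently Baldi,
Binyamini, Daw and Urbanik~\cite[Theorem~1.6]{BBDU} showed that a Hecke
correspondence $T\subset\Acal_g\times\Acal_g$ has height
$O(\deg(T)\log\deg(T))$, and they asked~\cite[\S5]{BBDU} whether
arbitrary special subvarieties obey a polynomial height bound. Their
argument compares heights at the two ends of an isogeny. It relies on
the fact that all of the correspondences cover one fixed variety, which
is not the case for, say, the Hilbert modular varieties of varying
fields. We show that a polynomial bound always holds, with any exponent
greater than one.

\begin{theorem}
\label{thm:intro}
Let $S\subset\PP^N$ be a Shimura variety.
\begin{enumerate}
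\item[(a)]
For every $\e>0$, all special subvarieties $Z\subset S$ satisfy
\[
  h(Z)\ll_\e \deg(Z)\,\Delta(Z)^\e.
\]
\item[(b)]
If $S$ is of abelian type, for example if $S=\Acal_g$, then all special
subvarieties $Z\subset S$ satisfy
\[
  h(Z)\ll \deg(Z)\log 2\Delta(Z).
\]
\end{enumerate}
The implied constants depend only on $S$ and its embedding, and in
\textup{(a)} on $\e$.
\end{theorem}

Cohen's theorem shows that the logarithm in (b) cannot be replaced by a
function of slower growth. The proof of (b) quotes the recent
preprint~\cite{OpenAI} for the nonexistence of Landau--Siegel zeros,
while (a) is independent of that result. Arithmetic B\'ezout converts
Theorem~\ref{thm:intro} into a bound for intersections.

\begin{corollary}
\label{cor:intro}
Fix a closed subvariety $V\subset S$ defined over $\Qbar$. For every
special subvariety $Z\subset S$, the irreducible components
$W_1,\dots,W_s$ of $V\cap Z$ satisfy
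\[
  h(W_1)+\dots+h(W_s)\ll_{V,\e}\deg(Z)\,\Delta(Z)^\e.
\]
If $S$ is of abelian type, then $\Delta(Z)^\e$ may be replaced by
$\log2\Delta(Z)$.
\end{corollary}

We prove Theorem~\ref{thm:intro} by reducing it to the case of special
points, where the work on the Andr\'e--Oort conjecture supplies the
required estimates. Let $D=\deg(Z)$. An interpolation argument
(Proposition~\ref{prop:interp}) shows that
\[
  h(Z)\ll D\Bigl(\max_{P\in\Sigma}h(P)+\log2D\Bigr)
\]
for any finite set $\Sigma\subset Z(\Qbar)$ that lies on no proper
hypersurface section of $Z$ of degree at most $2D$. The main task is to
find such a set consisting of special points whose fields of definition
have degree polynomial in $\Delta(Z)$. This is
Theorem~\ref{thm:points}, and its proof has three steps. A topological
estimate for the monodromy of $Z$ gives a prime $p\ll D^c$ at which the
group attached to $Z$ has good reduction. The spectral gap at $p$ then
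produces rational elements of that group, with small denominators, that
are close to prescribed rotations. The fixed points of these elements
are special, and B\'ezout's theorem bounds the number of their Galois
conjugates.

\section{Heights and essential minima}
\label{section:heights}

We write $h(P)$ for the absolute logarithmic height of a point in
projective space, formed with the Euclidean norm at the archimedean
places. The height of a polynomial is the height of its vector of
coefficients, and the height of a linear subspace is the height of its
Pl\"ucker vector. The usual Weil height of an algebraic number is
denoted $h_W$. For these notions see~\cite{BG}.

\begin{definition}
Let $Y\subset\PP^N$ be an irreducible variety defined over $\Qbar$. The
\emph{height} $h(Y)\ge0$ is the height of the Chow form of its closure,
normalized as by Philippon~\cite{Philippon}. For a point this agrees
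with the height just defined. The \emph{essential minimum} $\mu(Y)$ is
the infimum of the numbers $\theta$ such that the points of height at
most $\theta$ are Zariski dense in $Y$.
\end{definition}

These quantities are related by Zhang's
inequality~\cite[Theorem~5.2]{Zhang},
\begin{equation}
  \label{eqn:zhang}
  \mu(Y)\le\frac{h(Y)}{\deg(Y)}\le(1+\dim Y)\,\mu(Y).
\end{equation}
The following lemma lets us change the level, the center, and the
projective embedding of a Shimura variety.

\begin{lemma}
\label{lemma:finite}
Let $f:V\to V'$ be a finite morphism between locally closed subvarieties
of projective spaces over $\Qbar$. For irreducible closed subvarieties
$Z\subset V$, with $Z'=f(Z)$, we have
\begin{gather*}
  \deg(Z)\asymp\deg(Z'),\qquad
  [\QQ(Z):\QQ]\asymp[\QQ(Z'):\QQ],\\
  1+\mu(Z)\asymp1+\mu(Z'),
\end{gather*}
where the implied constants are independent of $Z$.
\end{lemma}

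\begin{proof}
There is a finite open cover of $V$ on each member of which $f$ is given
by homogeneous forms. Hence $\deg(Z')\ll\deg(Z)$, and
$h(f(P))\ll1+h(P)$ for $P\in V(\Qbar)$. Since $Z$ is a component of
$f^{-1}(Z')$, B\'ezout's theorem applied to the graph of $f$ gives
$\deg(Z)\ll\deg(Z')$.

On a nonempty open subset of any irreducible subvariety of $V$, each
affine coordinate of $P$ satisfies an equation whose coefficients are
fixed polynomials in the affine coordinates of $f(P)$, with nonvanishing
leading coefficient. Noetherian induction therefore gives
$h(P)\ll1+h(f(P))$ on $V$, and the comparison of essential minima
follows. Finally, over a number field of definition for $f$, the
conjugates of $Z$ map onto the conjugates of $Z'$, and the number of
them with a given image is at most the largest cardinality of a fiber
of $f$.
\end{proof}

We now show that the essential minimum can be bounded using finitely
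many points. Effective forms of Zhang's inequality of this type go back
to David and Philippon~\cite{DP}. Our proof recovers an equation from
points by means of determinants and then specializes at roots of unity,
two devices that Kawaguchi and Silverman~\cite[\S2]{KS} used to bound
the height of a morphism.

\begin{proposition}
\label{prop:interp}
Let $Y\subset\PP^N$ be an irreducible closed subvariety over $\Qbar$ of
dimension $n\ge1$ and degree $D$. Let $\Sigma\subset Y(\Qbar)$ be a set
of points of height at most $\theta$, and suppose that every form of
degree at most $2D$ that vanishes on $\Sigma$ also vanishes on $Y$. Then
\[
  \mu(Y)\ll_N\theta+\log2D.
\]
\end{proposition}

\begin{proof}
In this proof the implied constants depend only on $N$, and we put
$\theta'=\theta+\log2D$. The Chow form of $Y$ has degree at most $D$ in
each variable, so there are linear forms $\ell_0,\dots,\ell_n$ with
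coefficients in $\{0,1,\dots,D\}$ and with no common zero on $Y$. They
define a finite morphism $\lambda:Y\to\PP^n$ of degree $D$. For each
coordinate $x_i$ on $\PP^N$, the image of
\[
  \lambda_i=[\ell_0:\dots:\ell_n:x_i]:Y\longrightarrow\PP^{n+1}
\]
is defined by an irreducible form $F_i$ of degree $d_i\le D$, which we
may take to be monic in the last variable. The points of
$\lambda_i(\Sigma)$ have height $O(\theta')$. We claim that
\begin{equation}
  \label{eqn:hF}
  h(F_i)\ll d_i\theta'.
\end{equation}

Write $F=F_i$ and $d=d_i$, and let
\[
  r=\binom{d+n+1}{n+1},\qquad s=\binom{2d+n+1}{n+1}\le2^{n+1}r.
\]
Let $W$ be the space of forms of degree $2d$ on $\PP^{n+1}$ that vanish
on $\lambda_i(\Sigma)$. By hypothesis, $W$ consists exactly of the
multiples of $F$, so it has dimension $r$. It is the kernel of a matrix
with $s-r$ independent rows, each of which lists the monomials of degree
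$2d$ at a point of $\lambda_i(\Sigma)$. Up to sign and order, the maximal
minors of this matrix are Pl\"ucker coordinates for $W$. Hadamard's
inequality thus gives
\[
  h(W)\ll sd\theta'\ll rd\theta'.
\]

On the other hand, we may compute $h(W)$ from the exterior product $w$
of the $r$ forms obtained by multiplying $F$ by a monomial of degree
$d$. At a finite place $v$ we have $\|w\|_v=\|F\|_v^r$, because
multiplication by a nonzero form is injective over the residue field. At
an archimedean place, Gelfond's inequality~\cite[\S1.6]{BG} says that
\[
  \|FQ\|_v\ge e^{-O(d)}\|F\|_v\|Q\|_v
\]
for all forms $Q$ of degree $d$. This bounds all singular values of
multiplication by $F$ from below, so
$\|w\|_v\ge(e^{-O(d)}\|F\|_v)^r$. Hence $h(W)\ge r\bigl(h(F)-O(d)\bigr)$,
and \eqref{eqn:hF} follows.

Now let $\zeta=(1,\zeta_1,\dots,\zeta_n)$, where the $\zeta_j$ are roots
of unity. The characteristic polynomial of $x_i/\ell_0$ over the
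function field of $\PP^n$ is a power of its minimal polynomial. So for
$\zeta$ outside a proper closed subset of $\PP^n$, the fiber
$\lambda^{-1}(\zeta)$ consists of $D$ points $P_1,\dots,P_D$ and
\[
  \prod_{j=1}^D\Bigl(T-\frac{x_i}{\ell_0}(P_j)\Bigr)
  =F_i(\zeta,T)^{D/d_i}\qquad\text{for $0\le i\le N$.}
\]
The sum of the Weil heights of the roots of $F_i(\zeta,T)$ is at most
the height of this polynomial, which is at most $h(F_i)+O(d_i)$. Thus
\eqref{eqn:hF} yields
\[
  \sum_{j=1}^Dh(P_j)
  \le\sum_{i=0}^N\sum_{j=1}^Dh_W\Bigl(\frac{x_i}{\ell_0}(P_j)\Bigr)+O(D)
  \ll D\theta'.
\]
Each of these fibers therefore contains a point of height $O(\theta')$.
The admissible $\zeta$ are Zariski dense in $\PP^n$ and $Y$ is
irreducible of dimension $n$, so the points obtained in this way are
Zariski dense in $Y$.
\end{proof}

\section{An existence theorem for special points of small degree}
\label{section:points}

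Throughout this section we assume that $S$ is in the following
\emph{standard form}. (For background on Shimura varieties,
see~\cite{Milne}.) The group $G$ of the Shimura datum is adjoint, the
level $K\subset G(\AA_f)$ is neat, and
\[
  \pi:X\longrightarrow S=\Gamma\backslash X,\qquad
  \Gamma=K\cap G(\QQ)\cap G(\RR)^+,
\]
where $X$ is a connected hermitian symmetric domain. The group $\Gamma$
acts freely on $X$. The embedding $S\subset\PP^N$ is a Baily--Borel
embedding for which $\Lcal=\Ocal(1)$ restricts to a power of the
canonical bundle of $S$.

We fix a number field $k$, containing the reflex field, over which $S$
and its embedding are defined, and an embedding $G\subset\GL_m$ with
$K\subset\GL_m(\hat\ZZ)$. Implied constants depend only on these data.
The same holds for the exponent $c$, whose value may change from one
formula to the next.

\begin{theorem}
\label{thm:points}
Let $Z\subset S$ be a special subvariety of dimension $n\ge1$ and degree
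$D$. There is a finite set $\Sigma\subset Z$ of special points such that
\[
  [\QQ(P):\QQ]\ll D^c\,[\QQ(Z):\QQ]\qquad\text{for all $P\in\Sigma$,}
\]
and such that every form of degree at most $2D$ that vanishes on
$\Sigma$ also vanishes on $Z$.
\end{theorem}

Before starting the proof, we collect some standard facts. Let $\omega$
be the Chern form of the invariant metric on $\Lcal|_S$. It is a
K\"ahler form, and the associated metric on $X$ is given by a multiple
of the Killing form of $G$. Mumford's theory of good
metrics~\cite{Mumford} shows that
\begin{equation}
  \label{eqn:vol}
  \int_W\omega^{\dim W}=\deg(W)
\end{equation}
for every irreducible subvariety $W\subset S$.

Let $X_H$ be an irreducible component of $\pi^{-1}(Z)$, let $M\subset G$
be its generic Mumford--Tate group, and put
\[
  H=M^{\mathrm{der}},\qquad H_\infty=H(\RR)^+,\qquad
  \Gamma^+=\Gamma\cap H_\infty.
\]
Then $X_H$ is a totally geodesic orbit of $H_\infty$, and no
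$\QQ$-simple factor of $H$ has a compact group of real points.

Let $\Gamma_Z$ be the stabilizer of $X_H$ in $\Gamma$. It lies in the
normalizer $N_G(M)$. The group $N_G(M)/H$ is compact over $\RR$, because
the centralizer of $M$ fixes the points of $X_H$. The image of
$\Gamma_Z$ in this group is therefore finite, and hence trivial by
neatness. Thus
\[
  \Gamma^+\subset\Gamma_Z\subset H(\QQ).
\]
The map $\Gamma_Z\backslash X_H\to Z$ is finite and generically
injective (cf.~\cite[Lemma~2.2]{UY}), so it is the normalization of $Z$.
By Borel's density theorem, $\Gamma_Z$ is Zariski dense in $H$.

The connected semisimple subgroups of $G_\RR$ form finitely many
conjugacy classes~\cite{Richardson}. Consequently, as $Z$ varies, the
group $H(\RR)$ and the pointed Riemannian $H_\infty$-space $X_H$ run
through only finitely many isomorphism classes. \emph{Constants that
depend only on these real objects may therefore be chosen independently
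of $Z$.} In particular $[\Gamma_Z:\Gamma^+]\ll1$. We give $H_\infty$ the
Haar measure that pushes forward to $\omega^n$ on $X_H$, and then
\eqref{eqn:vol} implies
\begin{equation}
  \label{eqn:covol}
  \operatorname{vol}(\Gamma^+\backslash H_\infty)\ll D.
\end{equation}

\begin{definition}
Let $\gh\subset\Mat_m(\QQ)$ be the Lie algebra of $H$ and let
$\gh_\ZZ=\gh\cap\Mat_m(\ZZ)$. We denote by $\disc(H)$ the absolute value
of the discriminant of the Killing form of $\gh$ on the lattice
$\gh_\ZZ$. It is a positive integer.
\end{definition}

We need a small prime that does not divide $\disc(H)$. Primes of this
kind are controlled in~\cite{DJK,EMMV} by means of Prasad's volume
formula. For our purpose a crude bound suffices, and it has a
topological proof.

\begin{lemma}
\label{lemma:disc}
We have $\log\disc(H)\ll D^c$.
\end{lemma}

\begin{proof}
Embed $\PP^N(\CC)$ in the real vector space of hermitian matrices by
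$z\mapsto(z_i\bar z_j/\|z\|^2)$. If $Q$ is a form, then
$|Q(z)|^2/\|z\|^{2\deg Q}$ is a polynomial of degree $\deg Q$ on this
space. Choose a semialgebraic triangulation of the closure of $S(\CC)$
that is compatible with the boundary. The open stars of the open
simplices contained in $S(\CC)$ form a finite cover of $S(\CC)$ by
contractible open semialgebraic sets $U_i$. Fix sections $s_i:U_i\to X$
of $\pi$. Each $U_i\cap U_j$ has finitely many connected components, so
there is a finite set $\Tcal\subset\Gamma$ such that on each of them
$s_i=\tau s_j$ for some $\tau\in\Tcal$. None of this depends on $Z$.

The closure of $Z$ is the zero set of forms of degree at most $D$. There
is also a form $Q$ of degree less than $D$ such that
$Z^\circ=Z\cap\{Q\ne0\}$ is smooth and nonempty: project the closure of
$Z$ finitely and birationally onto a hypersurface, and take a nonzero
partial derivative of its equation. Thus $Z^\circ\cap U_i$ is defined
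inside $U_i$ by one real equation and one real inequality, both of
degree at most $D$. By the Milnor--Thom bound~\cite[Chapter~7]{BPR}, the
total number $J$ of connected components of the sets $Z^\circ\cap U_i$
satisfies $J\ll D^c$.

Form a graph with these components as vertices. Join a component of
$Z^\circ\cap U_i$ to a component of $Z^\circ\cap U_j$ by an edge labeled
$\tau$ if they share a point at which $s_i=\tau s_j$. This graph is
connected. Path lifting shows that the image of $\pi_1(Z^\circ)$ in
$\Gamma$ consists of the products of labels along closed walks from a
base vertex. Choosing a spanning tree, we see that the image is
generated by words in $\Tcal$ of length at most $2J$. Since $Z^\circ$ is
Zariski open in the manifold $\Gamma_Z\backslash X_H$, the image is
conjugate to $\Gamma_Z$. Conjugation by $\Gamma$ does not change
$\disc(H)$, so we may assume that $\Gamma_Z$ has a symmetric generating
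set $\Tcal_Z$ consisting of integer matrices whose entries are at most
$\exp(O(D^c))$ in absolute value.

It remains to pass from the group to its Lie algebra. Since $H_\CC$
belongs to one of finitely many conjugacy classes, its ideal in the
coordinate ring of $\Mat_m$ is generated in degrees at most $e$, with
$e$ independent of $Z$. Let $\Pcal$ be the space of rational polynomials
on $\Mat_m$ of degree at most $e$, and let $I_j\subset\Pcal$ consist of
those that vanish on all words in $\Tcal_Z$ of length at most $j$. Then
\[
  I_{j+1}=\{R\in I_j: R(\tau\,\cdot\,)\in I_j
  \text{ for all $\tau\in\Tcal_Z$}\},
\]
so the decreasing sequence $I_j$ is constant from $j=\dim\Pcal$ onward.
By Zariski density, its limit $I$ generates the ideal of $H$. Thus $I$
is the kernel of an integer matrix with $\dim\Pcal$ columns and with
entries of size $\exp(O(D^c))$, and $\gh$ is the common kernel of the
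differentials at the identity of the elements of $I$. Two applications
of Cramer's rule give a $\QQ$-basis of $\gh$ consisting of integer
matrices with entries of size $\exp(O(D^c))$. The Gram determinant of
this basis for the Killing form is a nonzero multiple of $\disc(H)$, and
it too has size $\exp(O(D^c))$.
\end{proof}

For $\gamma\in G(\QQ)$ we write
\[
  K_\gamma=K\cap\gamma^{-1}K\gamma,\qquad \nu(\gamma)=[K:K_\gamma].
\]
The next proposition is a quantitative form of the density of
$H(\QQ)\cap H_\infty$ in $H_\infty$. The use of a spectral gap to prove
such statements is well known, see for example~\cite{GGN}. What matters
here is the uniformity in $H$.

\begin{proposition}
\label{prop:approx}
Let $\Omega_1,\Omega_2\subset H_\infty$ be open sets whose images in
$\Gamma^+\backslash H_\infty$ have measure at least $\delta>0$ for the
invariant probability measure. Then there is an element
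\[
  \gamma\in H(\QQ)\cap\Omega_1\Omega_2^{-1}
  \qquad\text{with}\qquad \nu(\gamma)\ll(D/\delta)^c.
\]
\end{proposition}

We use the following uniform version of property $(\tau)$.

\begin{theorem}[{\cite{Clozel,Oh}; see also \cite{GMO} and
\cite[\S4]{EMMV}}]
\label{thm:tau}
There is an integer $q=q(m)\ge1$ with the following property. Let
$\mathbf H$ be an absolutely almost simple, simply connected group over
a number field $E$ with $[E:\QQ]\dim\mathbf H\le m^2$, and let $v$ be a
finite place at which $\mathbf H$ is unramified. Consider the
representation of $\mathbf H(E_v)$ on the space
$L^2_0(\mathbf H(E)\backslash\mathbf H(\AA_E))$ of functions of integral
zero. Its $q$th tensor power is tempered.
\end{theorem}

(When the $E_v$-rank is at least two, this comes from Oh's uniform
bounds for matrix coefficients. The remaining groups have type $A_1$ or
${}^2A_2$, where one uses the known bounds toward the Ramanujan
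conjecture.)

\begin{proof}[Proof of Proposition~\textup{\ref{prop:approx}}]
Choose a constant $p_0\ge\max\{m,9\}$ such that for every prime $p>p_0$,
the group $K_p=G(\QQ_p)\cap\GL_m(\ZZ_p)$ is a direct factor of $K$. By
Lemma~\ref{lemma:disc} and Chebyshev's estimate, there is a prime
\[
  p_0<p\ll D^c\qquad\text{with}\qquad p\nmid\disc(H).
\]
Let $\iota:\Ht\to H$ be the simply connected cover, and write
$\Ht=\prod_i\Res_{E_i/\QQ}\mathbf H_i$ with each $\mathbf H_i$
absolutely almost simple. For each $i$ choose a place $v_i$ of $E_i$
above $p$.

A Lie algebra over $\ZZ_p$ that is free of finite rank and has perfect
Killing form is the Lie algebra of an adjoint semisimple group
scheme~\cite[Theorem~1.2]{Vasiu}. This applies to $\gh_\ZZ\otimes\ZZ_p$.
Hence $\mathbf H_i$ is unramified at $v_i$, and the group scheme has a
Galois stable pinning over an unramified extension of $\ZZ_p$. Let $e^+$
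be the sum of the simple root vectors that belong to the factors indexed
by the pairs $(i,v_i)$. It is part of the principal
$\mathfrak{sl}_2$-triple of the product of these factors. The other
nilpotent member $e^-$ of this triple is an integral combination of
negative simple root vectors. Both are Galois invariant, so
$e^\pm\in\gh_\ZZ\otimes\ZZ_p$. The triple integrates to a homomorphism
\[
  \phi:\SL_2(\QQ_p)\longrightarrow
  \prod_i\mathbf H_i(E_{i,v_i})\subset\Ht(\QQ_p)
\]
whose projection to each factor has finite kernel and closed image.

The elementary matrices are sent by $\iota\phi$ to the matrices
$\exp(te^\pm)$. Since $p>m$, it follows that
$\iota\phi(\SL_2(\ZZ_p))\subset K_p$. Put $a=\phi(\diag(p,p^{-1}))$. The
$\SL_2(\ZZ_p)$-double coset of $\diag(p,p^{-1})$ contains an elementary
matrix with entry $1/p$, so $\iota(a)^{\pm1}$ has entries in
$p^{-m}\ZZ_p$. Conjugation by $\iota(a)^{\pm j}$ therefore carries the
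congruence subgroup of level $p^{2mj}$ of $K_p$ into $K_p$, which shows
that
\begin{equation}
  \label{eqn:nu}
  \nu(\gamma)\le p^{2m^3j}
  \qquad\text{for $\gamma\in G(\QQ)\cap K\iota(a)^{-j}K$ and $j\ge1$.}
\end{equation}

Let $[\Ht]=\Ht(\QQ)\backslash\Ht(\AA)$. As a representation of
$\SL_2(\QQ_p)$, the space $L^2_0([\Ht])$ is an orthogonal sum of
subspaces, each of which is the tensor product of some
$L^2_0(\mathbf H_i(E_i)\backslash\mathbf H_i(\AA_{E_i}))$ with a unitary
representation. Temperedness is preserved by restriction to a closed
subgroup and by tensoring with a unitary representation. So by
Theorem~\ref{thm:tau}, the $q$th tensor power of each summand is
tempered. In a tempered representation, the matrix coefficients of
$\SL_2(\ZZ_p)$-fixed unit vectors are bounded by the Harish-Chandra
function~\cite{CHH}, whose value at $\diag(p^j,p^{-j})$ is at most
$(2j+1)p^{-j}\le p^{-j/2}$. Taking $q$th roots and adding the summands
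by the Cauchy--Schwarz inequality, we obtain
\begin{equation}
  \label{eqn:mixing}
  \Bigl|\langle a^jf_1,f_2\rangle-\int f_1\int f_2\Bigr|
  \le p^{-j/(2q)}\|f_1\|_2\|f_2\|_2
\end{equation}
for all real $f_1,f_2\in L^2([\Ht])$ that are fixed by
$\phi(\SL_2(\ZZ_p))$.

Let $\tilde K=\iota^{-1}(K)\subset\Ht(\AA_f)$. By strong approximation,
every point of $[\Ht]$ has a representative $(y,\kappa)$ in
$\Ht(\RR)\times\tilde K$. Since $\Ht(\RR)$ is connected, sending this
point to $\Gamma^+\iota(y)$ defines a map
$[\Ht]\to\Gamma^+\backslash H_\infty$. The map is $\tilde K$-invariant
and $\Ht(\RR)$-equivariant, so it respects the invariant probability
measures. Let $f_i$ be the pullback of the characteristic function of
the image of $\Omega_i$, and let $j$ be the least positive integer with
$p^{-j/(2q)}<\delta$. Then $p^j\le p\delta^{-2q}$, and
\eqref{eqn:mixing} shows that $\langle a^jf_1,f_2\rangle>0$.

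This means that there are $\sigma\in\Ht(\QQ)$ and
$(y_i,\kappa_i)\in\Ht(\RR)\times\tilde K$ with
\[
  \sigma\cdot(y_2,\kappa_2a^j)=(y_1,\kappa_1),\qquad
  \iota(y_i)=\gamma_iw_i,\quad \gamma_i\in\Gamma^+,\quad w_i\in\Omega_i.
\]
The rational element $\gamma=\gamma_1^{-1}\iota(\sigma)\gamma_2$ equals
$w_1w_2^{-1}$ in $H(\RR)$ and lies in $K\iota(a)^{-j}K$ in $G(\AA_f)$.
The proposition now follows from \eqref{eqn:nu}.
\end{proof}

Rational elements give rise to special points as follows.

\begin{lemma}
\label{lemma:fixed}
Let $\gamma\in H(\QQ)\cap H_\infty$ be regular semisimple, and let $x$
be an isolated fixed point of $\gamma$ on $X_H$. Then $P=\pi(x)$ is a
special point and
\[
  [\QQ(P):\QQ]\ll\nu(\gamma)\,D\,[\QQ(Z):\QQ].
\]
\end{lemma}

\begin{proof}
The point $x$ is a homomorphism from the Deligne torus to $M_\RR$ that
commutes with $\gamma$. It therefore factors through the identity
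component of the centralizer of $\gamma$ in $M$, which is a torus over
$\QQ$. Hence $P$ is special.

The Hecke correspondence of $\gamma$ consists of the two finite \'etale
morphisms
\[
  \alpha,\beta:\mathrm{Sh}_{K_\gamma}\longrightarrow\mathrm{Sh}_K,
  \qquad \alpha[z,g]=[z,g],\quad\beta[z,g]=[z,g\gamma^{-1}],
\]
between the full Shimura varieties of levels $K_\gamma$ and $K$. They
are defined over the reflex field. We restrict them to
$S'=\alpha^{-1}(S)\cap\beta^{-1}(S)$, which is a union of connected
components defined over $k$. Let $Y$ be the normalization of
$\alpha^{-1}(Z)\subset S'$, and let $Y_0\subset Y$ be the closed subset
on which $\alpha$ and $\beta$ agree. Both are defined over the
compositum $k'=k\QQ(Z)$.

The germ of $X_H$ at $x$ is identified by $z\mapsto[z,1]$ with an
analytic branch of $\alpha^{-1}(Z)$, and hence with the germ of $Y$ at a
point $y$. On this germ $\alpha=\pi$ and $\beta=\pi\circ\gamma$. Since
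$\pi$ is injective near $x$, the point $y$ is isolated in $Y_0$. So are
all of its conjugates over $k'$. As $P=\alpha(y)$, it suffices to prove
that $Y_0$ has at most $2^n\nu(\gamma)D$ irreducible components.

The maps $\alpha$ and $\beta$ extend to finite morphisms of Baily--Borel
compactifications, and $\alpha^*\Lcal\cong\beta^*\Lcal$, since both are
the bundle of automorphic forms of the same weight. Let $\bar Y$ be the
normalization of the closure of $\alpha^{-1}(Z)$. The bundle
$\Mcal=\alpha^*\Lcal\otimes\beta^*\Lcal$ is ample on $\bar Y$ and has
degree at most $2^n\nu(\gamma)D$. The set $Y_0$ is an open subset of the
common zero locus of the sections
\[
  \alpha^*x_i\otimes\beta^*x_j-\alpha^*x_j\otimes\beta^*x_i
\]
of $\Mcal$. Impose these equations one at a time. At each step the sum
of the $\Mcal$-degrees of the irreducible components does not increase,
and each such degree is a positive integer. This gives the required
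bound.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:points}}]
We write $B(x,\rho)$ for an open ball in $X_H$. By the theorem of
Kazhdan and Margulis~\cite{KM}, every complete manifold covered
isometrically by $X_H$ contains an embedded ball whose radius depends
only on $X_H$. So there are a constant $0<r\le1$, independent of $Z$,
and a point $x_0\in X_H$ such that $B(x_0,3r)$ injects into
$\Gamma_Z\backslash X_H$.

We first show that for every $y\in B(x_0,r)$ and every $0<\rho\le r$,
there is a point $x\in B(y,\rho)$ whose image $P=\pi(x)$ is special and
satisfies
\begin{equation}
  \label{eqn:net}
  [\QQ(P):\QQ]\ll(D/\rho)^c\,[\QQ(Z):\QQ].
\end{equation}

Since $X_H$ is hermitian, the stabilizer of $x_0$ contains a compact
Cartan subgroup $T$ of $H_\infty$. Fix a regular element $t\in T$, and
let $B_\eta$ be the ball of radius $\eta$ about the identity for a fixed
left invariant metric on $H_\infty$. The map
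\[
  H_\infty\times T\longrightarrow H_\infty,\qquad
  (u,t')\longmapsto ut'u^{-1},
\]
is a submersion at $(1,t)$, so it has a smooth local section there.
Hence we can choose $\eta\asymp\rho$ such that
$B_\eta x_0\subset B(x_0,r)$, and such that every element of
$tB_\eta B_\eta^{-1}$ has the form $ut'u^{-1}$ with $t'\in T$ regular
and $\dist(ux_0,x_0)<\rho$. A regular element $t'$ has no eigenvalue
equal to $1$ on the tangent space at $x_0$, so $x_0$ is an isolated
fixed point of $t'$.

Write $y=gx_0$ with $g\in H_\infty$, and let $\Omega_1=gtB_\eta$ and
$\Omega_2=gB_\eta$. Both sets carry $x_0$ into $B(x_0,2r)$, so they
inject into $\Gamma^+\backslash H_\infty$. By \eqref{eqn:covol}, their
images have probability measure $\gg\eta^{\dim H}/D$.
Proposition~\ref{prop:approx} now provides an element
\[
  \gamma=gut'u^{-1}g^{-1}\in H(\QQ)
  \qquad\text{with}\qquad\nu(\gamma)\ll(D/\rho)^c,
\]
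where $u$ and $t'$ are as above. It is regular semisimple and has the
isolated fixed point $x=gux_0\in B(y,\rho)$. Lemma~\ref{lemma:fixed}
gives \eqref{eqn:net}.

Next choose a maximal set of points $y_1,\dots,y_J\in B(x_0,r)$ at
mutual distance at least $4\rho$. A comparison of volumes gives
$J\gg\rho^{-2n}$. For each $j$ choose $x_j\in B(y_j,\rho)$ as above, and
let $\Sigma=\{\pi(x_1),\dots,\pi(x_J)\}$. The balls $B(x_j,\rho)$ are
disjoint and are contained in $B(x_0,3r)$.

Suppose that a form $Q$ of degree at most $2D$ vanishes on $\Sigma$, but
not on $Z$. Its zero set $W$ in $\Gamma_Z\backslash X_H$ has pure
dimension $n-1$ and passes through the center of each of our $J$ balls.
We apply Lelong's lower bound for the volume of an analytic set, in a
fixed coordinate chart of the homogeneous space $X$. It shows that the
part of $W$ in each ball has volume $\gg\rho^{2n-2}$. On the other hand,
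\eqref{eqn:vol} and the projection formula bound the volume of $W$ by
the degree of the divisor of $Q$ on the closure of $Z$. Therefore
\[
  \rho^{-2}\ll J\rho^{2n-2}\ll\int_W\omega^{n-1}\le2D^2.
\]
(When $n=1$, the integral is the number of points of $W$.) This is
impossible if $\rho$ is a sufficiently small constant multiple of $1/D$.
For that choice of $\rho$, the estimate \eqref{eqn:net} shows that
$\Sigma$ has both of the desired properties.
\end{proof}

\section{Height bounds}

We now need estimates for special points. Part (a) of the following
proposition is known, and part (b) is obtained by running Tsimerman's
argument~\cite{Tsimerman} in the absence of exceptional zeros.

\begin{proposition}
\label{prop:CM}
Let $S\subset\PP^N$ be a Shimura variety and let $P\in S$ be a special
point. Put $B=[\QQ(P):\QQ]$.
\begin{enumerate}
\item[(a)] For every $\e>0$ we have $h(P)\ll_\e B^\e$.
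\item[(b)] If $S$ is of abelian type, then $h(P)\ll\log2B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Lemma~\ref{lemma:finite} we may assume that $S$ is in standard
form. Let $T$ be the Mumford--Tate torus of $P$. Let $\disc(P)$ be the
product of the absolute discriminant of its splitting field and the
index of $K\cap T(\AA_f)$ in the maximal compact subgroup of $T(\AA_f)$.
Pila, Shankar and Tsimerman~\cite{PST} prove that
$h(P)\ll_\e\disc(P)^\e$ for every $\e>0$. Given this, Binyamini, Schmidt
and Yafaev~\cite[Theorem~1]{BSY} prove that $\disc(P)\ll B^c$. The two
bounds together give (a).

(b) A Shimura variety of abelian type has a finite cover, itself a
Shimura variety, that admits a finite morphism to some $\Acal_g$
preserving special points. So by Lemma~\ref{lemma:finite} we may assume
that $S=\Acal_g$. Let $A$ be the CM abelian variety corresponding to $P$
and let $R$ be the center of its endomorphism ring. We have
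\[
  h(P)\ll\max\{1,h_F(A)\}\qquad\text{and}\qquad|\disc R|\ll B^c,
\]
where $h_F$ is the stable Faltings height. The first inequality is from
\cite{Faltings} and the second is from \cite[\S5]{Tsimerman}. It is thus
enough to bound $h_F(A)$ from above by $O(\log|\disc R|)$.

Let $\Ocal$ be the maximal order of $R\otimes\QQ$, let $f=[\Ocal:R]$,
and let $\Lambda=H_1(A(\CC),\ZZ)$. The lattice $\Ocal\Lambda$ contains
$\Lambda$ with index at most $f^{2g}$, and it is a direct sum of ideals
in the rings of integers of the simple factors of $R\otimes\QQ$. The
complex structure on $\Lambda\otimes\RR$ belongs to $R\otimes\RR$. Hence
$A$ has an isogeny of degree at most $f^{2g}$ onto a product of abelian
varieties with complex multiplication by these rings of integers. Such
an isogeny changes $h_F$ by at most $g\log f$~\cite{Faltings}. Since
$\disc R=f^2\disc\Ocal$, we are reduced to showing that an abelian
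variety with complex multiplication by the ring of integers of a CM
field $E$ of degree at most $2g$ has Faltings height $O(\log d_E)$. Here
$d_E$ is the absolute value of the discriminant.

Let $\chi$ be the quadratic character of $E$ over its maximal real
subfield. The Faltings height in question depends only on the CM type.
By the averaged Colmez formula~\cite{AGHM,YZ} and the functional
equation, its average over the CM types of $E$ is
\[
  \frac12\frac{L'}{L}(1,\chi)+O(\log d_E).
\]
Faltings heights are bounded below in terms of $g$, so it remains to
bound $(L'/L)(1,\chi)$ from above by $O(\log d_E)$.

Stark~\cite[Lemmas~3 and~8]{Stark} showed that for a suitable constant
$c_0(g)>0$, any zero of $\zeta_E$ within distance $c_0/\log d_E$ of $1$
is real and is a zero of the zeta function of a quadratic subfield of
$E$. By~\cite{OpenAI}, no Dirichlet $L$-function vanishes for
$\Re s>7/8$. (We only need the weaker statement that there are no
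Landau--Siegel zeros, for which see also~\cite{Guo}.) Consequently every
nontrivial zero $\varrho$ of $L(s,\chi)$ satisfies
$|1-\varrho|\gg1/\log d_E$. With $s_0=1+1/\log d_E$, this implies
\[
  0\le\Re\frac1{1-\varrho}\ll\Re\frac1{s_0-\varrho}.
\]
The Hadamard factorization gives
\[
  \frac{L'}{L}(s,\chi)=\sum_\varrho\Re\frac1{s-\varrho}+O(\log d_E)
  \qquad\text{for $1\le s\le2$.}
\]
At $s=s_0$ the left side is $O(\log d_E)$ by the Euler product. Hence
the sum over $\varrho$ is $O(\log d_E)$ at $s=s_0$, and therefore also
at $s=1$.
\end{proof}

The three estimates are now assembled. In view of \eqref{eqn:zhang}, the
following statement is equivalent to Theorem~\ref{thm:intro}.

\begin{theorem}
\label{thm:main}
Let $S\subset\PP^N$ be a Shimura variety. Its special subvarieties
satisfy $\mu(Z)\ll_\e\Delta(Z)^\e$ for every $\e>0$. If $S$ is of
abelian type, they satisfy $\mu(Z)\ll\log2\Delta(Z)$.
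\end{theorem}

\begin{proof}
Shrinking the level and passing to the adjoint group gives finite
surjective morphisms $S\leftarrow S_1\to S_2$ with $S_2$ in standard
form. Images of special subvarieties under these maps, and components of
their inverse images, are special. By Lemma~\ref{lemma:finite} we may
therefore assume that $S$ is in standard form.

If $Z$ is a point, the theorem is Proposition~\ref{prop:CM}. Otherwise
let $\Sigma$ be the set provided by Theorem~\ref{thm:points}. Its points
are special and have degree $O(\Delta(Z)^c)$ over $\QQ$.
Proposition~\ref{prop:interp}, applied to the closure of $Z$, gives
\begin{equation}
  \label{eqn:transfer}
  \mu(Z)\ll\max_{P\in\Sigma}h(P)+\log2\deg(Z).
\end{equation}
The first assertion follows from Proposition~\ref{prop:CM}(a) with
$\e/c$ in place of $\e$, and the second follows from
Proposition~\ref{prop:CM}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:intro}}]
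We may assume that $V$ is irreducible. The closures of the $W_i$ are
among the components of the intersection of the closures of $V$ and $Z$.
Since heights are nonnegative, the arithmetic B\'ezout
theorem~\cite[Th\'eor\`eme~3]{Philippon} gives
\[
  \sum_ih(W_i)\le\deg(V)h(Z)+\deg(Z)h(V)+O_N\bigl(\deg(V)\deg(Z)\bigr).
\]
Now apply Theorem~\ref{thm:intro}.
\end{proof}

\section{Sharpness and lower bounds}

We close with some comments on the shape of the estimates in
Theorem~\ref{thm:intro}.

\begin{remark}
For a prime $\ell$, the curve $\Phi_\ell=0$ in $\PP^1\times\PP^1$ is
defined over $\QQ$ and has degree $2(\ell+1)$ in the Segre embedding.
By~\cite{Cohen}, its height has order of magnitude $\ell\log\ell$. Thus
Theorem~\ref{thm:intro}(b) is sharp up to the implied constant. Nor can
$\Delta(Z)$ be replaced by $\deg(Z)$, since the special points of the
$j$-line have degree one as varieties and have unbounded height.
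\end{remark}

\begin{remark}
The hypothesis that $S$ be of abelian type enters only through
Proposition~\ref{prop:CM}(b). By \eqref{eqn:transfer}, if the
logarithmic bound of Theorem~\ref{thm:intro}(b) holds for the special
points of any given Shimura variety, then it holds for all of its
special subvarieties.
\end{remark}

Our method gives no lower bounds, and it would be interesting to know
whether the behavior of the modular curves is typical.

\begin{question}
Let $S\subset\PP^N$ be a Shimura variety. Are there constants
$c_1,c_2>0$ such that every special subvariety $Z\subset S$ satisfies
\[
  \frac{h(Z)}{\deg(Z)}\ge c_1\log\Delta(Z)-c_2\,?
\]
\end{question}

\end{document}
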